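# Global continuation of solitary waves on inviscid boundary layers

Claude

*Autonomous unpublished manuscript*

## Abstract

Long waves on a boundary layer are formally described by the Benjamin–Ono equation. For a layer of uniform vorticity, Higuera and Jiménez computed a continuous family of solitary waves of the two-dimensional Euler equations which leads from the Benjamin–Ono soliton to the Sadovskii vortex patch. We prove that such a family exists. For general concave profiles, including that of Blasius, we obtain a connected set which contains solitary waves of every upstream speed, and we identify both of its limits. The proof combines a fixed point index with bounds valid for all monotone waves. The main obstacle is a possible broadening of the wave onto a conjugate flow with reversed velocity at the wall, and we exclude it by an explicit flow force inequality.

## 1 Introduction

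We study solitary waves in an ideal fluid which fills the half-plane $\Pi=\mathbb R\times(0,\infty)$. Far from the wave the velocity is $(U(y),0)$, where $U$ is concave and non-decreasing, and
$$U(0)=0,\quad U(\infty)=1,\quad m:=\int_0^\infty(1-U)\,dy<\infty,\quad 1-C_0y\le U'(y)\le1 .$$
The values $U'(0)=U(\infty)=1$ only fix the units. Examples are the uniform vorticity layer $U=\min(y,1)$, the Blasius profile and the suction profile $1-e^{-y}$.

Let $\gamma$ be the right derivative of $U$, extended by $1$ to $y\le0$. Then $\gamma(y)=\mu((y,\infty))$ for a probability measure $\mu$ on $(0,\infty)$ with
$$\int h\,d\mu=1,\qquad\int h^2\,d\mu=2m,\qquad\mu((0,h])\le C_0h .$$
A wave which travels upstream with speed $c>0$ is steady in a frame where the undisturbed stream function is $\Psi_c(y)=cy+\int_0^yU$. Put $F_c(s)=\mu\{h:\Psi_c(h)>s\}$, so that $\Psi_c''=F_c(\Psi_c)$. We look for a stream function $\psi$ with
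$$\Delta\psi=F_c(\psi)\ \text{ in }\Pi,\qquad\psi(x,0)=0,\qquad u:=\Psi_c-\psi\in C_0(\overline\Pi).\tag{1}$$
Then $(\psi_y,-\psi_x)$ solves the steady Euler equations. Any region where $\psi<0$ carries the vorticity of the wall streamline.

We call $(c,u)$ a *monotone solitary wave* if (1) holds, $u\not\equiv0$, $u$ is even in $x$ and non-increasing in $|x|$, and $\psi/y$ is non-decreasing in $y$. The set of these waves is denoted by $\mathcal S\subset(0,\infty)\times C_0(\overline\Pi)$. The streamline with upstream height $h$ is then a graph $y=\eta(x,h)$, and the eddy $\{\psi<0\}$ has the form $\{0<y<e(x)\}$.

The Benjamin–Ono equation was derived formally for boundary layers by Zhuk and Ryzhov [22] and by Smith and Burggraf [19]. For the uniform layer, Higuera and Jiménez [11] solved the full problem numerically. They found a continuous family of solitary waves which starts from Benjamin–Ono solitons and approaches one half of the touching vortex pair of Sadovskii and Pierrehumbert [18]. That limiting object was constructed only recently, by Huang and Tong [12] and by Choi, Jeong and Sim [7]. In a channel with two layers of constant vorticity, Matthies, Sewell and Wheeler [17] found small solitary waves, and Doak, Matthies, Sewell and Wheeler [8] found large periodic waves. We have found no proof in the literature that the half-plane family exists.

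Our aim is to construct this family, for every profile as above. The first result is proved in Sects. 2 and 4.1.

**Theorem 1.1** *The set $\mathcal S$ has a connected subset $\mathcal C$ which contains waves of every speed $c\in(0,\infty)$. Every $(c,u)\in\mathcal S$ satisfies $\Delta u\in L^1$, $\nabla u\in L^2$ and*
$$2\sqrt3\,c\le e(0)\le\sup_{x,h}\,(\eta(x,h)-h)\le C(1+c),$$
*where $C$ depends only on $U$.*

The range of speeds is sharp, since there are no waves of elevation with $c\le0$ (Proposition 2.7). The two limits are identified in Sects. 3 and 4.2.

**Theorem 1.2** *Let $(c_n,u_n)\in\mathcal S$.*

(i) *If $c_n\to0$, then for each $h>0$, uniformly in $x$,*
$$c_n^{-1}\big(\eta_n(x/c_n,h)-h\big)\to\frac4{1+x^2}.$$

(ii) *If $c_n\to\infty$, then along a subsequence $c_n^{-1}\eta_n(c_nx,h)\to\tilde e(x)$ for each $h>0$, uniformly in $x$. The function $\tilde e$ is continuous, even, non-increasing in $|x|$ and compactly supported, with $\tilde e(0)\ge2\sqrt3$. The set $\{0<y<\tilde e(x)\}$ and its mirror image form a Sadovskii vortex patch of unit strength and speed.*

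In the setting of [11] the family can be taken to be a curve; see Sect. 4.3.

**Theorem 1.3** *If $U=\min(y,1)$, there is a continuous map $\mathbb R\ni s\mapsto(c_s,u_s)\in\mathcal S$ with $c_s\to0$ as $s\to-\infty$ and $c_s\to\infty$ as $s\to\infty$.*

We do not prove that the wave of a given speed is unique, and we do not treat the axisymmetric waves also computed in [11].

We obtain $\mathcal C$ as a limit of continua for truncated problems, as Amick and Toland [2] did for water waves. These continua come from an index computation of the kind used by Benjamin, Bona and Bose [4]. The monotonicity of $\psi/y$ was observed for the Sadovskii patch in [12], and a quantitative version of it gives our upper bound. Loss of compactness is excluded by the flow force, a device also used by Chen, Walsh and Wheeler [6]. Here a single inequality (Proposition 2.4) gives the lower bound on the amplitude and rules out broadening at small, finite and large speeds.

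We end with a comparison with inviscid damping. In a periodic channel, small Gevrey perturbations of suitable monotone shear flows converge to shear flows [13,16]. The known traveling waves near Couette flow are close to it only in norms of low regularity [5,10,14]. The half-plane behaves differently.

**Corollary 1.4** *Suppose also that $U$ is smooth, that $U(y)=y$ for small $y$ and that $U=1$ for large $y$. Then for every $k$, the waves in $\mathcal S$ with small $c$ satisfy $\|\nabla u\|_{H^k(\Pi)}\le C_kc^{1/2}$.*

Thus there are perturbations of $U$, arbitrarily small in $H^k$, whose vertical velocity does not decay in time.

**Notation**

- A function is *bell-shaped* if it is non-negative, even in $x$ and non-increasing in $|x|$.
- $\|\cdot\|$ is the supremum norm, and $W=1+c$. Constants $C$ depend only on $U$ unless the context indicates otherwise.
- $P_s(x)=s/(\pi(x^2+s^2))$ is the Poisson kernel, $|D|$ is the multiplier with symbol $|\xi|$, and $\varphi_R=\varphi(\cdot/R)$.
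- A *majorant* is a bounded function $g(y)\ge0$ with $\int_0^\infty(1+y)g\,dy<\infty$. Each $\gamma(\cdot-a)$ is a majorant.

## 2 Qualitative properties

### 2.1 The Green function

Let
$$G(x,y,y')=\frac1{4\pi}\log\frac{x^2+(y+y')^2}{x^2+(y-y')^2},\qquad\mathcal G\omega(x,y)=\iint_\Pi G(x-x',y,y')\,\omega(x',y')\,dx'dy'.$$
The kernel is bell-shaped in $x$, and
$$\int G\,dx=\min(y,y'),\quad G\ge\frac{yy'}{\pi(x^2+(y+y')^2)},\quad\partial_yG=\tfrac12\big(\operatorname{sgn}(y'-y)P_{|y-y'|}+P_{y+y'}\big).\tag{2}$$
Hence $\int|\partial_yG|\,dx\le\min(1,Cy'/y)$, while $\int|\partial_xG|\,dx=\pi^{-1}\log|(y+y')/(y-y')|$. Together these give $\int|\nabla G|\,dx\le k(y/y')$ with $k\in L^2(0,\infty)$.

**Lemma 2.1** *Let $g$ be a majorant and $0\le\omega\le g(y)$.*

(i) *$\mathcal G\omega$ is the unique bounded solution of $-\Delta u=\omega$, $u(x,0)=0$. It lies in $W^{2,p}_{loc}$ for $p<\infty$, and its $C^{1,1/2}(\overline\Pi)$ norm is bounded in terms of $g$.*

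(ii) *$\mathcal G\omega\le\int\min(y,y')g(y')\,dy'$ and $|\nabla\mathcal G\omega|\le q_g(y):=\int k(y/y')g(y')\,dy'$. Moreover $\|q_g\|_{L^2}\le C\int y^{1/2}g\,dy$.*

(iii) *For $R<\infty$, $\mathcal G$ maps $\{0\le\omega\le g1_{|x|<R}\}\subset L^1$ continuously onto a relatively compact subset of $C_0(\overline\Pi)$.*

*Proof* Item (ii) follows from (2) and Minkowski's inequality. Item (i) follows from (ii), odd reflection and elliptic regularity. For (iii), the region $y'>R'$ contributes at most $\int_{R'}^\infty yg\,dy$. On the remaining rectangle the kernel is bounded in $L^2$ uniformly in $(x,y)$, and tends to zero in $L^2$ as $(x,y)\to\infty$. Now use (i) and the Arzelà–Ascoli theorem. □

For patches, the first statement of the next lemma is due to Huang and Tong [12].

**Lemma 2.2** *Let $\nu\not\equiv0$ have a majorant, and be bell-shaped in $x$ and non-increasing in $y$. Then $v=\mathcal G\nu$ is bell-shaped and $v/y$ is strictly decreasing in $y$. If $\nu=0$ for $y\ge2$, then, with an absolute constant $C$,*
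$$v(0,\tfrac12)\le C\big(4v(0,\tfrac14)-2v(0,\tfrac12)\big).\tag{3}$$

*Proof* Convolutions of bell-shaped functions are bell-shaped. Write $\nu(x,y)=\int1_{y<b}\,d\lambda_x(b)$ with $\lambda_x\ge0$. Then $v/y=\iint H(x-x',y,b)\,d\lambda_{x'}(b)\,dx'$, where, for $Y\in\mathbb R^3$ with $|Y|=y$,
$$H(x,y,b)=\frac1y\int_0^bG(x,y,y')\,dy'=\frac1{4\pi^2}\int_{|Y'|<b}\frac{dY'}{|Y'|\,(x^2+|Y-Y'|^2)}.$$
This is the convolution in $\mathbb R^3$ of a non-constant radially non-increasing function with a strictly radially decreasing one. Hence $H$ is strictly decreasing in $y$.

The function $b^{-2}H$ extends continuously to $b=0$ with value $1/(2\pi(x^2+y^2))$. So for $0<b\le2$,
$$H(x,\tfrac14,b)-H(x,\tfrac12,b)\ge b^2/C\quad(|x|\le1),\qquad H(x,\tfrac12,b)\le Cb^2/(1+x^2)\quad(x\in\mathbb R).$$
Since $i(x)=\int b^2d\lambda_x=2\int y\nu\,dy$ is bell-shaped, $\int i/(1+x^2)\,dx\le C\int_{-1}^1i\,dx$. This proves (3). □

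### 2.2 Properties of solutions

Let $\mathcal K_b$ consist of the bounded, continuous, bell-shaped functions $u$ on $\overline\Pi$ such that $u(x,0)=0$ and $(\Psi_0-u)/y$ is non-decreasing in $y$. The set $\mathcal K=\mathcal K_b\cap C_0(\overline\Pi)$ is closed and convex and contains $0$.

Let $c\ge0$, $u\in\mathcal K_b$ and $\psi=\Psi_c-u$. As $\psi/y$ is non-decreasing, $\psi(x,\cdot)$ is non-positive on an interval $[0,e(x)]$, and positive and strictly increasing beyond it. So for $h>0$ the equation $\psi(x,\eta)=\Psi_c(h)$ has a unique root $\eta(x,h)\ge h$. The displacement $\delta=\eta-h$ is bell-shaped, and we put $a=\sup\delta$. Letting $h\to0$ gives $e\le a$. By convexity, $\Psi_c(\delta)\le\Psi_c(\eta)-\Psi_c(h)=u(x,\eta)$, and hence
$$Wa-m\le\Psi_c(a)\le\|u\|.\tag{4}$$
The perturbation of the vorticity is
$$f_c(y,u):=F_c(\Psi_c(y)-u)-\gamma(y)=\int1_{h\le y<\eta(x,h)}\,d\mu(h)\le\gamma(y-a).\tag{5}$$
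By Lemma 2.1(i), $\mathcal S$ consists of the pairs with $c>0$, $u\in\mathcal K\setminus\{0\}$ and $u=\mathcal Gf_c(y,u)$.

Suppose that $c_n\to c$ and that $u_n\to u$ boundedly and locally uniformly. Then $\eta_n\to\eta$ pointwise, so by (5)
$$f_{c_n}(\cdot,u_n(x,\cdot))\to f_c(\cdot,u(x,\cdot))\quad\text{in }L^1((1+y)\,dy)\text{ for every }x.\tag{6}$$
If $\psi/y$ is strictly increasing in $y$, then also $e_n\to e$ pointwise.

For $0\le t<L\le\infty$ and $Q_t=(-t,t)\times(0,t)$, we define the truncated operator
$$T_{c,L,t}u=\mathcal G\omega,\qquad\omega=\max\{1_{|x|<L}\,f_c(y,u),\ (1-\gamma)1_{Q_t}\}.$$
The total vorticity $\Omega=\gamma+\omega\le1$ is bell-shaped in $x$ and non-increasing in $y$. Since $\mathcal G\gamma=y-\Psi_0$, Lemma 2.2 shows that $T_{c,L,t}$ maps $\mathcal K_b$ into itself. At a fixed point,
$$\psi=Wy-\mathcal G\Omega,\tag{7}$$
and $\psi/y$ is strictly increasing in $y$. For $L<\infty$, Lemma 2.1(iii) and (4)–(6) show that $(c,t,u)\mapsto T_{c,L,t}u\in\mathcal K$ is continuous and maps bounded sets to relatively compact sets.

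Put $\mathcal F(s)=\frac12c^2+\int_0^sF_c$ and, for $s\ge0$, $V(s)=\Psi_c'(\Psi_c^{-1}(s))$. Then $\mathcal F=\frac12V^2$ for $s\ge0$ and $\mathcal F=\frac12c^2+s$ for $s\le0$.

**Lemma 2.3** *Let $c\ge0$, and let $u\in\mathcal K_b$ be independent of $x$ and solve $u=\mathcal Gf_c(y,u)$. Then either $u=0$, or $e=2c>0$.*

*Proof* The quantity $\frac12\psi'^2-\mathcal F(\psi)$ is constant and vanishes at infinity. So $\psi'=V(\psi)$ and $\psi=\Psi_c(y-e)$ for $y>e$. If $e=0$, then $u=0$. Otherwise $\psi=\frac12y(y-e)$ on $[0,e]$, and $c=\psi'(e)=e/2$. □

The second alternative is the conjugate flow.

### 2.3 Integral identities

**Proposition 2.4** *Let $c>0$ and $u=\mathcal G\omega\in\mathcal K$, where $0\le\omega\le f_c(y,u)$. Then for every $x$,*
$$e\,(12c^2-e^2)+12\int_e^\infty(\psi_y-V(\psi))^2dy\le12\int_0^\infty u_x^2\,dy.\tag{8}$$
*If $u\ne0$, then $e(0)\ge2\sqrt3\,c$ and $\|u\|\ge2\sqrt3\,c^2$.*

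*Proof* Let $\Phi(y,u)=\int_0^uf_c(y,s)\,ds$ and $x_1\ge0$. We integrate
$$u_x\Delta u=\tfrac12\partial_x(u_x^2-u_y^2)+\partial_y(u_xu_y)$$
over $x>x_1$. There are no contributions from infinity, because $\nabla u\to0$ there and $|\nabla u|\le q_{\gamma(\cdot-a)}\in L^2$. As $u_x\le0$,
$$\tfrac12\int(u_y^2-u_x^2)(x_1,y)\,dy=-\iint_{x>x_1}\omega u_x\le\int\Phi(y,u(x_1,y))\,dy.$$
Next, $\Phi=\mathcal F(\Psi_c)-\mathcal F(\psi)-\gamma u$, which gives
$$\tfrac12u_y^2-\Phi=\tfrac12\psi_y^2+\mathcal F(\psi)-\Psi_c'^2+(\Psi_c'u)_y.$$
For $y>e$ we write $\frac12\psi_y^2+\mathcal F(\psi)=\frac12(\psi_y-V(\psi))^2+V(\psi)\psi_y$. The difference
$$\int_e^RV(\psi)\psi_y\,dy-\int_0^R\Psi_c'^2\,dy=-\int_{\psi(x_1,R)}^{\Psi_c(R)}V\,ds$$
tends to zero as $R\to\infty$, and so does $(\Psi_c'u)(x_1,R)$. Therefore
$$\int_0^e\big(\tfrac12\psi_y^2+\psi+\tfrac12c^2\big)dy+\tfrac12\int_e^\infty(\psi_y-V(\psi))^2dy\le\tfrac12\int u_x^2\,dy.$$
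Among functions which vanish at $0$ and $e$, the minimum of $\int_0^e(\frac12\psi_y^2+\psi)\,dy$ is $-e^3/24$. This proves (8).

At $x=0$ the right-hand side of (8) vanishes. If $e(0)<2\sqrt3c$, then $e(0)=0$ and $\psi_y=V(\psi)$ on the axis. So $u(0,\cdot)=0$, and hence $u=0$. Finally, $u(0,e(0))=\Psi_c(e(0))\ge c\,e(0)$. □

Since $\int_0^\infty|u_x|\,dx\le\|u\|$, averaging (8) gives, for any majorant $g$ of $\omega$,
$$\frac1X\int_X^{2X}e\,(12c^2-e^2)\,dx\le12\int_0^\infty q_g\min\Big(q_g,\frac{\|u\|}X\Big)dy.\tag{9}$$
The right-hand side tends to zero as $X\to\infty$.

The second identity involves the bell-shaped functions
$$\sigma=\int\omega\,dy,\qquad I=\int y\omega\,dy,\qquad\tau=u_y(\cdot,0)=\int P_y*\omega(\cdot,y)\,dy.$$
Any $\varphi\in W^{2,1}(\mathbb R)$ lies in the domain of the generator of the Poisson semigroup on $L^1$. Hence there is a bounded non-decreasing function $\varepsilon$, depending on $\varphi$, with $\varepsilon(0+)=0$ and
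$$\big\|P_s*\varphi_R-\varphi_R+\tfrac sR(|D|\varphi)_R\big\|_{L^1}\le s\,\varepsilon(s/R).\tag{10}$$

**Proposition 2.5** *Let $c\ge0$, and let $u=\mathcal G\omega\in\mathcal K$ with $\omega=f_c(y,u)$. Then*
$$\int\big(c\sigma-\tfrac12\tau^2\big)\varphi_R\,dx+\frac1R\int I\,(|D|\varphi)_R\,dx=\iint(\varphi_R)'u_xu_y+E_1,\tag{11}$$
$$\int(\sigma-\tau)\varphi_R\,dx=\frac1R\int I\,(|D|\varphi)_R\,dx+E_2,\tag{12}$$
*where*
$$|E_1|+|E_2|\le2\iint\gamma(y)\,\omega(0,y')\,(y+y')\,\varepsilon\Big(\frac{y+y'}R\Big)dy\,dy'.$$

*Proof* For each $x$, both $\int F_c(\psi)\psi_y\,dy$ and $\int\gamma\Psi_c'\,dy$ equal $\mathcal F(\infty)-\mathcal F(0)$. Subtracting,
$$\int\big((U+c)\omega-\gamma u_y-\omega u_y\big)dy=0.\tag{13}$$
We multiply by $\varphi_R$ and integrate in $x$. Integration by parts gives
$$\iint\varphi_R\,\omega u_y=\tfrac12\int\tau^2\varphi_R\,dx+\iint(\varphi_R)'u_xu_y.$$
By (2), (10) and $\int_0^\infty\gamma\,dy=1$,
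$$\iint\varphi_R\,\gamma u_y=\iint\varphi_RU\omega-\frac1R\int I\,(|D|\varphi)_R\,dx+E_1.$$
This proves (11). Identity (12) follows directly from (10). □

**Corollary 2.6** *In Proposition 2.5, if $c=0$, then $u=0$. If $c>0$, then $\omega\in L^1$, $\nabla u\in L^2$ and*
$$\int\tau(\tau-2c)\,dx=0.\tag{14}$$

*Proof* Take $\varphi$ bell-shaped with $\varphi(0)=1$, and let $R\to\infty$. The errors $E_j$ tend to zero. So does $R^{-1}\int I(|D|\varphi)_R\,dx$, because $I$ vanishes at infinity. With $q=q_{\gamma(\cdot-a)}$, the double integral in (11) is at most a constant times $\int q\min(q,\|u\|/R)\,dy\to0$. Hence
$$\int\tau(2c-\tau)\varphi_R\,dx\to0.$$
If $c=0$, this gives $\tau=0$, so $\omega=0$. If $c>0$, then $0\le\tau\le c$ for large $|x|$, and monotone convergence gives $\tau\in L^1$ and (14). Finally, $\iint\omega=\int\tau$ and $\iint|\nabla u|^2=\iint u\omega$. □

The next statement assumes no symmetry and no functional relation between $\psi$ and the vorticity.

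**Proposition 2.7** *Let $c\in\mathbb R$, $0\le\omega\in L^1\cap L^\infty(\Pi)$, $\omega\ne0$ and $u=\mathcal G\omega$. If $\Psi_c-u$ is the stream function of a steady Euler flow, then $c>0$.*

*Proof* The left-hand side of (13) is the horizontal flux of vorticity, minus that of the shear flow. It is therefore independent of $x$. It is also integrable in $x$, so it vanishes. We integrate it over $\mathbb R$. By (2), $\iint\gamma u_y=\iint U\omega$, and the antisymmetric part of $\partial_yG$ drops out of $\iint\omega u_y$. Thus
$$c\iint\omega=\frac12\iint\!\!\iint P_{y+y'}(x-x')\,\omega(x,y)\,\omega(x',y')>0.\qquad\square$$

### 2.4 An upper bound

**Proposition 2.8** *Let $c\ge0$, $K=50W$ and $0\le t\le K<L\le\infty$. If $u\in\mathcal K_b$ is a fixed point of $T_{c,L,t}$, then $t<K$, $\|u\|\le CW^2$ and $a\le CW$.*

*Proof* *Step 1: the eddy contains no large square.* Suppose that $\Omega=1$ on $(-K,K)\times(0,R)$ for some $R\ge K$. By (2),
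$$\mathcal G\Omega\ge\frac{Ky}{13\pi}>Wy\quad\text{on }(-K,K)\times(0,2R).$$
By (7), $\psi<0$ there, and so $\Omega=1$ there. Iterating contradicts the decay of $\Omega$ as $y\to\infty$. Hence $t<K$ and, by monotonicity, $\psi(K,K)>0$.

*Step 2: $\psi\ge-4K^2$.* Extend $\psi_-=\max(-\psi,0)$ by zero to $\mathbb R^2$. It is bounded and satisfies $\Delta\psi_-\ge-1$. By Step 1 it vanishes outside $\{|x|<K\}\cup\{0<y<K\}$, and hence on at least half of any disc of radius $4K$. The mean value inequality gives $\|\psi_-\|\le\frac12\|\psi_-\|+2K^2$.

*Step 3: rescaling.* Let $N=\|\mathcal G\Omega\|\ge\|u\|$, and suppose that $N/W^2\to\infty$ along a sequence of fixed points. Put
$$\ell=N/W,\qquad\nu=(\ell/W)\,\Omega(\ell\,\cdot),\qquad v=\mathcal G\nu=N^{-1}(\mathcal G\Omega)(\ell\,\cdot).$$
Then $\ell/W\to\infty$, $\sup v=1$ and $\psi(\ell\,\cdot)=N(y-v)$. Step 2 gives $v\le y+o(1)$ uniformly. Since $F_c(s)\le\gamma(s/W)$,
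$$\nu\le\ell\gamma(\ell(y-v))+(\ell/W)1_{Q_{K/\ell}}.$$
Fix $\epsilon\in(0,\frac14)$ and let $E=\{y-v\ge\epsilon\}$. By Lemma 2.1(ii) and $\gamma(s)\le2m/s^2$,
$$\mathcal G(\nu1_E)\le\int_0^\infty y\,\ell\gamma\big(\ell\max(\epsilon,y-1)\big)\,dy+\frac{K^2}{2W\ell}\to0.$$
So the supremum of $\mathcal G(\nu1_{\Pi\setminus E})$ tends to $1$. By the maximum principle for bounded harmonic functions, it equals the supremum over $\Pi\setminus E$. Hence there is eventually a point with $v\ge1-\epsilon$ and $y-v<\epsilon$. At that point $y\ge\frac12$, so $v/y\ge1-2\epsilon$. By Lemma 2.2, $v(0,y)/y\ge1-2\epsilon$ for all $y\le\frac12$.

As $\epsilon$ is arbitrary and $v\le y+o(1)$, we obtain $v(0,y)/y\to1$ for $y=\frac14$ and $y=\frac12$. The same limits hold for $\mathcal G(\nu1_{y<2})$, because $\{y\ge2\}\subset E$. This contradicts (3). The bound on $a$ follows from (4). □

### 2.5 Convergence of solution sequences

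**Proposition 2.9** *Let $c_n>0$, $c_n\to c\in[0,\infty)$ and $L_n\to\infty$, where $L_n=\infty$ is allowed. Let $u_n\in\mathcal K\setminus\{0\}$ be fixed points of $T_{c_n,L_n,0}$. Then a subsequence converges uniformly on $\overline\Pi$ to some $u$. If $c>0$, then $(c,u)\in\mathcal S$. If $c=0$, then $u=0$.*

*Proof* By Proposition 2.8, the vorticities $\omega_n$ have a common majorant $g$. A subsequence of $u_n$ converges locally uniformly to some $u\in\mathcal K_b$. By (6), $u=\mathcal G\omega$ with $\omega=f_c(y,u)$, and $e_n\to e$ pointwise.

In the same way, the translates $u(\cdot+s,\cdot)$ converge as $s\to\infty$ to a solution $w(y)$, whose eddy height is $e_\infty=\lim_{x\to\infty}e(x)$. In (9) we first let $n\to\infty$ and then $X\to\infty$, and obtain
$$e_\infty(12c^2-e_\infty^2)\le0.$$
This excludes $e_\infty=2c>0$, so $w=0$ by Lemma 2.3. In particular, $\int y\,\omega(R,y)\,dy\to0$ as $R\to\infty$. Now
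$$|u_n-u|\le\mathcal G\big(|\omega_n-\omega|1_{|x|<R}\big)+\int y\big(\omega_n(R,y)+\omega(R,y)\big)dy.$$
By Lemma 2.1(iii) and (6), the convergence is uniform, so $u\in\mathcal K$. If $c>0$, then $u\ne0$ by Proposition 2.4. If $c=0$, then $u=0$ by Corollary 2.6. □

## 3 The small-amplitude limit

Let $(c,u)$ run through a sequence in $\mathcal S$ with $c\to0$. We suppress the index and pass to subsequences freely. Proposition 2.9 and (4) give $a\to0$. Since $2\sqrt3c\le e(0)\le a$, we may assume that $c/a\to\lambda\in[0,\infty)$. We will often use that $U(1)\min(y,1)\le U(y)\le\min(y,1)$.

### 3.1 A long-wave profile

To leading order, $\delta$ is invariant under the positive operator
$$\mathcal Pb(x,h)=\frac1{U(h)}\iint G(x-x',h,h')\,b(x',h')\,dx'\,d\mu(h'),$$
which satisfies $\mathcal P1=1$ and preserves bell-shaped functions.

**Lemma 3.1** *Let $B=\mathcal P^2\delta$ and $M=\sup B\le a$. Then*
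$$|\delta-\mathcal P\delta|+|\delta-B|\le Ca^2/U(h),\qquad|B-\mathcal PB|\le Ca^2,\tag{15}$$
*and $M\ge a/C$ for small $c$.*

*Proof* We have $u(x,\eta)=\Psi_c(\eta)-\Psi_c(h)=U(h)\delta+O(a^2)$. Since $|u_y|\le\sigma(0)\le a$, also $u(x,\eta)=u(x,h)+O(a^2)$. Next,
$$\int|G(x,h,h'+s)-G(x,h,h')|\,dx\le s,$$
so (5) gives $u(x,h)=U(h)\mathcal P\delta+O(a^2)$. Thus $r=\delta-\mathcal P\delta$ satisfies $|r|\le Ca^2/U$.

From $\mu((0,h])\le C_0h$ we get $\mathcal P(1/U)\le C(1+\log_+(1/h))$. Since $\min(h,h')/U(h)\le C(1+h')$, it follows that $\mathcal P^2(1/U)\le C$. Now (15) follows from $\delta-B=r+\mathcal Pr$ and $B-\mathcal PB=\mathcal P^2r$.

By concavity, $u(x,\eta)\ge\int_h^\eta U\ge\frac12\delta\,U(\eta)$. Lemma 2.1(ii) with $g=\omega(0,\cdot)$ gives $u\le CU(y)\int(1+h)\delta(0,h)\,d\mu$. Therefore
$$a\le C\int(1+h)\,\delta(0,h)\,d\mu\le CM+C\int(1+h)\min\big(a,Ca^2/U\big)\,d\mu=CM+o(a).\qquad\square$$

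We may thus assume that $M/a\to\beta>0$.

**Lemma 3.2** *There is a bell-shaped function $A$ with $A(0+)=\beta$ such that each of*
$$a^{-1}\delta(X/a,h)\ \ (h>0\text{ fixed}),\qquad a^{-1}\sigma(X/a),\qquad a^{-1}I(X/a),\qquad a^{-1}\tau(X/a)$$
*converges to $A(X)$ at every point of continuity $X>0$. Moreover $\beta\ge(1+\sqrt3)\lambda$.*

*Proof* Let $d(X,h)$ be a weak-$*$ limit of $a^{-1}\delta(X/a,h)$ in $L^\infty(dX\,d\mu)$. The kernel $a^{-1}G(\cdot/a,h,h')$ is an approximate identity of mass $\min(h,h')$. So for each $h$, the functions $a^{-1}\mathcal P\delta(X/a,h)$ converge weakly to $U(h)^{-1}\int\min(h,h')\,d(X,h')\,d\mu(h')$. By (15),
$$U(h)\,d(X,h)=\int\min(h,h')\,d(X,h')\,d\mu(h')\quad\text{a.e.}$$
Multiplying by $d(X,h)$ and integrating against $\mu$ gives
$$\iint\min(h,h')\big(d(X,h)-d(X,h')\big)^2d\mu(h)\,d\mu(h')=0.$$
Hence $d=A(X)$, and $a^{-1}\delta(X/a,h)$ converges weakly to $A$ for every $h$. The same holds for $\sigma=\int\delta\,d\mu$ and $I=\int(h\delta+\frac12\delta^2)\,d\mu$, and for $\tau$ by (12) with $R=1/a$. All of these functions are bell-shaped, so weak convergence implies convergence at points of continuity. By (15), $A\le\beta$.

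We next exclude concentration at $X=0$. Choose $h$ with $B(0,h)\ge M-a^2$. Then $\mathcal P(M-B)(0,h)\le Ca^2$ by (15). By (2), for every $h$ and $R>0$,
$$\frac1{U(h)}\int_{|x|>R}G(x,h,h')\,dx\ge\frac2\pi\,\frac{h'}{R+1+h'}.$$
As $B$ is bell-shaped, the choice $R=X/a$ yields
$$\int\frac{M-B(X/a,h')}a\,\frac{h'}{X+a+ah'}\,d\mu(h')\le C.$$
Fatou's lemma gives $\beta-A(X)\le CX$, so $A(0+)=\beta$.

Finally, with $e=e(0)$,
$$ce+\tfrac12\gamma(e)e^2\le\Psi_c(e)=u(0,e)\le e\,\sigma(0).$$
Hence $\sigma(0)\ge c(1+\sqrt3\,\gamma(a))$. Here $\gamma(a)\to1$, while $\sigma(0)\le M+o(a)$ by (15). □

### 3.2 The Benjamin–Ono soliton

*Proof of Theorem 1.2(i)* We take $R=1/a$ in (11). By Lemma 2.1(ii) with $g=\omega(0,\cdot)$, the double integral is $O(a^2)$. By (5),
$$|E_1|\le2a\iint\gamma(y)(y+h+1)\,\varepsilon(a(y+h+1))\,dy\,d\mu(h)=o(a).$$
Dividing by $a$ and using Lemma 3.2, we find
$$|D|A+\lambda A=\tfrac12A^2\tag{16}$$
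when tested against any $\varphi\in W^{2,1}$. Translating $\varphi$ to infinity shows that $A(\infty)\in\{0,2\lambda\}$.

Suppose that $A(\infty)=2\lambda$. Then $b=A-2\lambda\ge0$ vanishes at infinity, and $|D|b=\lambda b+\frac12b^2$. For a bell-shaped $\varphi$ with $\varphi(0)=1$,
$$\tfrac12\int b^2\varphi_R\,dX\le\int b(RX)\,|D|\varphi(X)\,dX\to0\quad\text{as }R\to\infty.$$
So $A\equiv2\lambda$ and $\beta=2\lambda$. This is impossible, because $\beta>0$ and $\beta\ge(1+\sqrt3)\lambda$.

Hence $\lambda>0$ and $A(\infty)=0$. By (16), $A$ is smooth, and Theorem A.3 gives $A=4\lambda/(1+\lambda^2X^2)$. The convergence of $\delta$ and $\tau$ in Lemma 3.2 is uniform in $X$. Indeed, these functions are monotone, the limit is continuous and vanishes at infinity, and $\delta(0,h)$ and $\tau(0)\le\sigma(0)$ are at most $M+o(a)$. After rescaling by $c$ instead of $a$, the limit is $4/(1+x^2)$. It does not depend on the subsequence, so the whole sequence converges. □

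The proof also shows that for waves in $\mathcal S$ with $c\to0$,
$$a\le Cc,\qquad c^{-1}\tau(x/c)\to4/(1+x^2)\ \text{ uniformly}.\tag{17}$$

*Proof of Corollary 1.4* We first bound the mass by splitting (14). Truong, Wahlén and Wheeler [20, Lemma 4.5] use a similar identity in this way for the Whitham equation. By (17), for small $c$ we have $\tau\le5c$ everywhere and $\tau\le c$ for $|x|\ge2/c$. Hence
$$c\int_{|x|>2/c}\tau\,dx\le\int_{|x|<2/c}\tau(\tau-2c)\,dx\le60c,$$
and so $\iint\omega=\int\tau\le80$. Since $\|u\|\le Ca\le Cc$, we get $\|\nabla u\|_{L^2}^2=\iint u\omega\le Cc$.

The derivatives of $f_c$ are bounded uniformly for $c\le1$, so $u$ is bounded in every $C^k$ by Schauder estimates. Also $f_c(y,0)=0$, and $\omega$ is supported in a fixed strip along the wall. Poincaré's inequality and elliptic regularity give, for $k\ge1$,
$$\|\nabla u\|_{H^k}\le C_k\big(\|\nabla u\|_{L^2}+\|\omega\|_{H^{k-1}}\big)\le C_k\|\nabla u\|_{H^{k-1}}.$$
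The claim follows by induction. □

## 4 Global continuation

### 4.1 The global continuum

*Proof of Theorem 1.1* The properties of individual waves are contained in Proposition 2.4, Corollary 2.6 and Proposition 2.8. It remains to construct $\mathcal C$.

Fix $n\ge2$, and let $L_n=100(1+n)$ and $c\in[1/n,n]$. We compute the fixed point index of $T=T_{c,L_n,0}$ relative to $\mathcal K$.

- By Proposition 2.4, $\theta T$ has no fixed point with $\|u\|=n^{-2}$ for $0\le\theta\le1$. So $T$ has index $1$ on $\{\|u\|<n^{-2}\}$.
- Choose $N_n>C(1+n)^2$, with $C$ as in Proposition 2.8. Then $T_{c,L_n,t}$ has no fixed point with $\|u\|=N_n$ for $0\le t\le K$, and none at all for $t=K$. So $T$ has index $0$ on $\{\|u\|<N_n\}$.

The index on $\{n^{-2}<\|u\|<N_n\}$ is therefore $-1$. Theorem A.1 gives a continuum $\Gamma_n^n$ of non-trivial fixed points $(c,u)$ whose projection to the $c$-axis is $[1/n,n]$. By Lemma A.2 there are subcontinua $\Gamma_n^2\subset\Gamma_n^3\subset\dots\subset\Gamma_n^n$ such that $\Gamma_n^j$ has projection $[1/j,j]$.

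For each $j$, the set $\bigcup_n\Gamma_n^j$ is relatively compact by Proposition 2.9. Along a diagonal subsequence, $\Gamma_n^j$ converges in the Hausdorff metric to a continuum $\Gamma^j$ with projection $[1/j,j]$, and $\Gamma^j\subset\mathcal S$ by the same proposition. These continua increase with $j$, so $\mathcal C=\bigcup_j\Gamma^j$ is connected. □

### 4.2 Analysis of the large-amplitude limit

*Proof of Theorem 1.2(ii)* Put $\tilde\Omega_n=\Omega_n(c_n\,\cdot)$, $v_n=\mathcal G\tilde\Omega_n$ and $\tilde e_n=c_n^{-1}e_n(c_n\,\cdot)$. By (7),
$$c_n^{-2}\psi_n(c_n\,\cdot)=(1+c_n^{-1})y-v_n.$$
For $c_n\ge1$, Proposition 2.8 gives $\tilde\Omega_n\le\gamma(c_n(y-C))\le\gamma(y-C)$. Along a subsequence, $\tilde\Omega_n\to\tilde\Omega$ weak-$*$ and $v_n\to v=\mathcal G\tilde\Omega$ locally uniformly. Since $\tilde e_n(0)\ge2\sqrt3$, we have $v(0,2\sqrt3)\ge2\sqrt3$. Thus $\tilde\Omega\ne0$, and $v/y$ is strictly decreasing in $y$ by Lemma 2.2.

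It follows that $\{v>y\}=\{0<y<\tilde e(x)\}$ for a bounded, continuous, bell-shaped function $\tilde e$ with $\tilde e(0)\ge2\sqrt3$. Both $\tilde e_n(x)$ and $c_n^{-1}\eta_n(c_nx,h)$ converge to $\tilde e(x)$. By (5), $\tilde\Omega=1_{\{v>y\}}$. Hence $-\Delta v=1_{\{v>y\}}$, which is the equation for a vortex patch translating with unit speed.

Let $e_\infty=\lim_{x\to\infty}\tilde e(x)$. Letting $x\to\infty$ in $v(x,\tilde e(x))=\tilde e(x)$ gives $\frac12e_\infty^2=e_\infty$. On the other hand, (8) rescales to
$$\tilde e_n(12-\tilde e_n^2)\le12\int(\partial_xv_n)^2dy.$$
We average as in (9), with $g=\gamma(\cdot-C)$, and pass to the limit. This gives $e_\infty(12-e_\infty^2)\le0$, so $e_\infty=0$.

Consequently $v/y\le v_y(x,0)\to0$ as $|x|\to\infty$, and $\tilde e$ has compact support. The patch is therefore bounded and meets the wall along a segment. The convergence of the streamlines is uniform by monotonicity. □

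### 4.3 A curve of waves on the uniform layer

Let $U=\min(y,1)$, so that $\mu$ is the unit mass at $h=1$. A wave is determined by its interface $\eta(\cdot,1)=1+A$. Let $\mathcal X$ be the Banach space of even $C^1$ functions $A$ such that $A$ and $A'$ vanish at infinity. For $A\in\mathcal X$ with $A>-1$, put $\psi_A=Wy-\mathcal G1_{y<1+A}$ and
$$\mathcal N(c,A)(x)=\psi_A(x,1+A(x))-c-\tfrac12.$$
For a wave in $\mathcal S$ we have $\psi_y\ge\psi/y>0$ on the interface, so $A\in\mathcal X$ with $A'=-\psi_x/\psi_y$. Together with Lemmas 2.1 and 2.2, this identifies $\mathcal S$ homeomorphically with the set of zeros of $\mathcal N$ for which $c>0$ and $A\neq0$ is bell-shaped.

**Lemma 4.1** *The map $\mathcal N$ is real analytic with values in $\mathcal X$. At each $(c,A)\in\mathcal S$, the derivative $D_A\mathcal N$ is Fredholm, and all zeros of $\mathcal N$ near $(c,A)$ belong to $\mathcal S$.*

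*Proof* *Analyticity.* Write $\xi=x-x'$, $\eta_1=1+A(x)$, $\eta_2=1+A(x')$ and $\zeta=(\eta_1-\eta_2)/\xi$. The derivative of $\mathcal N$ with respect to $A$ is $\mathcal L_Ab=pb-\mathcal G_Ab$, where $p=\partial_y\psi_A(x,\eta_1)$. Explicitly,
$$\mathcal G_Ab=\frac1{4\pi}\int\log\frac{\xi^2+(\eta_1+\eta_2)^2}{\xi^2(1+\zeta^2)}\,b(x')\,dx',$$
$$p=W-\frac1{4\pi}\int\log\frac{\xi^2(1+\zeta^2)(\xi^2+(\eta_1+\eta_2)^2)}{(\xi^2+\eta_1^2)^2}\,dx'.$$
For complex $A$ near a real one in $\mathcal X$, every factor inside the logarithms has positive real part. Both kernels are then holomorphic in $A$ and bounded by $C\log(1+\xi^{-2})$. So $p$ and $\mathcal G_A$ depend analytically on $A$ as operators on $C_0(\mathbb R)$. Analyticity of $\mathcal N$ follows from
$$\mathcal N(c,A)=\int_0^1\mathcal L_{\theta A}A\,d\theta,\qquad\partial_x\mathcal N(c,A)=\mathcal L_AA'.\tag{18}$$

*A compactness property.* Fix $(c,A)\in\mathcal S$. We claim:

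($*$) If $b_n$ is bounded in $C_0(\mathbb R)$, $b_n\to0$ weak-$*$ in $L^\infty$, and $p|b_n|\le|\mathcal G_Ab_n|+o(1)$ uniformly, then $\|b_n\|\to0$.

Indeed, $\mathcal G_Ab_n\to0$ locally uniformly and $p>0$, so $b_n\to0$ locally uniformly. As $|x|\to\infty$, we have $p\to1+c$, while the $L^1$ norm of the kernel of $\mathcal G_A$ tends to $1$. Hence $\|b_n\|\le\vartheta\|b_n\|+o(1)$ with $\vartheta<1$.

*Fredholmness.* Let $r\ge0$. Suppose that $b_n$ is bounded in $\mathcal X$, that $b_n\to0$ locally uniformly, and that $(\mathcal L_A+r)b_n\to0$ in $\mathcal X$. By ($*$), $\|b_n\|\to0$. Differentiating the second identity in (18) with respect to $A$ gives $(\mathcal L_Ab)'=\mathcal L_Ab'+\mathcal Mb$. By the formulas for the kernels,
$$\|\mathcal Mb\|\le C\|b\|+C\int\min\Big(\|b'\|,\frac{\|b\|}{|\xi|}\Big)\frac{d\xi}{1+|\xi|},$$
with $C$ depending on $A$. Thus $\|\mathcal Mb_n\|\to0$, and ($*$) applied to $b_n'$ gives $b_n\to0$ in $\mathcal X$.

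By the Arzelà–Ascoli theorem, it follows that every bounded sequence with convergent image under $\mathcal L_A+r$ has a Cauchy subsequence. So $\mathcal L_A+r$ is semi-Fredholm for all $r\ge0$. It is invertible for large $r$, and hence $\mathcal L_A$ is Fredholm of index zero.

*Monotonicity.* At any zero of $\mathcal N$, (18) gives, for $x>0$,
$$p(x)A'(x)=\int_0^\infty\big[G(x-x',\eta_1,\eta_2)-G(x+x',\eta_1,\eta_2)\big]A'(x')\,dx',\tag{19}$$
and the bracket is positive. In particular $A'<0$ on $(0,\infty)$ for waves in $\mathcal S$. Suppose that zeros $(c_n,A_n)\to(c,A)\in\mathcal S$ are not bell-shaped. Let $b_n$ be $\max(A_n',0)1_{x>0}$, normalized so that $\|b_n\|=1$. Then $b_n\to0$ pointwise, and (19) gives $p_nb_n\le\mathcal G_{A_n}b_n$. Since $p_n\to p$ and $\mathcal G_{A_n}\to\mathcal G_A$ in norm, this contradicts ($*$). □

*Proof of Theorem 1.3* By Lemma 4.1 and a Lyapunov–Schmidt reduction, $\mathcal S$ is locally homeomorphic to a real analytic subset of a finite-dimensional space. Such sets are triangulable [15], so $\mathcal S$ is locally path connected. Let $\Sigma$ be the component of $\mathcal S$ which contains $\mathcal C$. It is path connected, and $c\colon\Sigma\to(0,\infty)$ is onto. This map is also proper, by Proposition 2.9.

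The components of $\Sigma\cap\{c<1/j\}$ are open and path connected, and each has a boundary point with $c=1/j$. Those which reach $c<1/(j+1)$ therefore meet the compact set $\Sigma\cap\{c=1/(j+1)\}$, so there are finitely many of them. König's lemma gives nested components $O_1\supset O_2\supset\cdots$ with $O_j\subset\{c<1/j\}$. Choose a point in each $O_j$ and join it to the next one within $O_j$. This produces a path along which $c\to0$. The same argument gives a path along which $c\to\infty$, and we join the two in $\Sigma$. □

## Appendix A: Results from the literature

A continuum is a compact connected set. We use the fixed point index for compact maps on a closed convex subset $\mathcal K$ of a Banach space, together with the Leray–Schauder continuation principle [1,9].

**Theorem A.1** *Let $O\subset\mathcal K$ be bounded and relatively open, and let $T\colon[c_1,c_2]\times\overline O\to\mathcal K$ be continuous and compact. Suppose that $T(c,\cdot)$ has no fixed point on $\partial O$ for any $c$, and has non-zero index on $O$. Then $\{(c,u):T(c,u)=u\}$ contains a continuum which meets both $c=c_1$ and $c=c_2$.*

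The following is a consequence of Whyburn's separation lemma [21, Chap. I].

**Lemma A.2** *If a continuous real function maps a metric continuum onto a set containing $[c_1,c_2]$, then it maps some subcontinuum onto $[c_1,c_2]$.*

The last result is due to Amick and Toland [3].

**Theorem A.3** *Let $\lambda>0$. Every non-zero smooth solution of $|D|A+\lambda A=\frac12A^2$ on $\mathbb R$ which tends to zero at infinity is a translate of $4\lambda/(1+\lambda^2X^2)$.*
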